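# Common zeros of analytic vector fields in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonatti proved in 1992 that two commuting analytic vector fields X, Y on a manifold of dimension at most 4 have a common zero in every block of zeros of X with nonzero index. We prove this in every dimension and for any number of fields, under a condition weaker than commutation. We also prove that a connected Lie group fixes a point in all of its analytic actions on compact manifolds of nonzero Euler characteristic if and only if it is supersoluble.

## 1. Introduction

Manifolds are real analytic and second countable, and have no boundary unless stated otherwise. A *block* of a vector field $X$ is a compact, relatively open subset $K$ of its zero set. Take a compact neighbourhood $W$ of $K$ containing no other zeros. The *index* of $K$ is the signed number of zeros in $W$ of a small generic perturbation of $X$. It is determined by $W$ and the direction of $X$ along $\partial W$. The block is *essential* if its index is nonzero.

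A field $Y$ *tracks* $X$ if $[Y,X]=cX$ with $c$ continuous. A connected Lie group is *supersoluble* if its Lie algebra has a complete flag of ideals. Examples are the abelian, nilpotent and real triangular groups.

### Previous results

- Bonatti [B] proved that if $X,Y$ are commuting analytic fields and $\dim M\le4$, then $Y$ vanishes somewhere in each essential block of $X$. Hirsch [H3] extended this to arbitrary commuting families in dimension 3.
- For analytic tracking fields, the same conclusion was known in dimension 2 (Hirsch [H1], Hirsch–Turiel [HT]).
- On compact surfaces with $\chi\ne0$, continuous actions of connected abelian and nilpotent groups have fixed points (Lima [L], Plante [Pl]). So do analytic actions of supersoluble groups (Hirsch–Weinstein [HW]).
- For commuting fields of finite smoothness there are partial results in dimension 3 [BS, ABS].

Hirsch [H2] asked whether Bonatti's theorem extends to three or more fields, or to dimensions greater than 4. He also asked whether a connected nilpotent group can act without a fixed point on a compact manifold of dimension greater than 2 with $\chi\neq0$. We settle the first question completely, and the second for analytic actions.

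### New results

Call analytic vector fields $Y_1,\dots,Y_m$ a *triangular system* if there are continuous functions $c_{ij}^l$ with
$$[Y_i,Y_j]=\sum_{l\le j}c_{ij}^l\,Y_l\qquad\text{for all }i,j .$$

**Theorem A.** *Let $Y_1,\dots,Y_m$ be a triangular system on a manifold of any dimension. Every essential block of $Y_1$ contains a common zero of $Y_1,\dots,Y_m$.*

**Corollary B.** *Let $K$ be an essential block of an analytic vector field $X$.*

1. *Every family of pairwise commuting analytic fields containing $X$ has a common zero in $K$.*
2. *Every analytic field tracking $X$ has a zero in $K$.*

**Theorem C.** *For a connected Lie group $G$, the following are equivalent.*

1. *$G$ is supersoluble.*
2. *Every analytic action of $G$ on a compact manifold $M$, possibly with boundary, with $\chi(M)\ne0$ has a fixed point.*

**Corollary D.** *Every analytic action of a connected semisimple Lie group with finite centre on a compact manifold with $\chi\neq0$ has a compact orbit.*

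Theorems A and C fail in the $C^\infty$ category, by the smooth versions of Lima's example (see [H1]). We make no claim about smooth commuting fields.

### Method

We start from the argument of [H1], which has its source in [B]. A tracking field $Y$ preserves the zeros and the direction of $X$. Analyticity then provides invariant strata, none of which is a point unless there is a common zero. Away from the dependency set $\{X\wedge Y=0\}$, the two fields are joined by a nonvanishing linear homotopy.

In high dimension we do not analyse this dependency set. Along the top stratum of zeros, we replace $Y$ by a generic equivariant polynomial whose dependency set misses a punctured normal disc. This pushes the zeros onto an invariant set of smaller dimension.

To repeat the step, the new field must retain some invariance. We achieve this by letting it depend on an auxiliary jet of a Euclidean structure, and by requiring invariance only asymptotically. Our use of jets of symmetries is in the spirit of Gromov [G], and the reduction to compact symmetry groups is in the spirit of Jänich [J] and Wall [W].

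## 2. The inductive statement

### 2.1 Definable sets

*Definable* means globally subanalytic, that is, definable in the o-minimal structure $\mathbb R_{\rm an}$. Any set described by a first-order condition on definable data is definable. We use the following standard facts [D, DM].

**(O1)** Dimension theory, $C^2$ cell decomposition, and definable choice, including the choice of representatives for a definable equivalence relation. Countable definable sets are finite. Definable subgroups of $GL(V)$ are closed and have finitely many components.

**(O2)** A positive definable function $\epsilon(s)$ satisfies $\epsilon(s)>s^\kappa$ for some integer $\kappa\ge1$ and all small $s>0$.

**(O3)** In a definable family over a base $\Sigma$, a fibrewise open definable set is open over each piece of some finite definable partition of $\Sigma$. Likewise, a fibrewise continuous definable map is continuous over each piece of such a partition ([D, Ch. 6], [S]).

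Embed the $n$-manifold $M$ as a closed analytic submanifold of a Euclidean space. We work only over a fixed bounded part of $M$, where the given analytic objects are definable. Tangent vectors at different points are compared in the ambient space. We put $\operatorname{dist}(y,\emptyset)=1$.

In statements about sequences we often omit the index. Constants in $O(\cdot)$ and $\asymp$ may depend on the sequence. Exponents never do.

### 2.2 The invariant ray

Fix a triangular system. Let $\Gamma$ be the family of time-$t$ maps of the fields $Y_i$, for $|t|\le t_0$ with $t_0$ small. It is a definable family with compact parameter set. A set $A$ is *invariant* if $hA=A$ for all $h\in\Gamma$. For a diffeomorphism or jet $h$ and a tangent vector $v$, we write $hv$ for $Dh(v)$.

If $x$ is not a common zero, let $\ell_x=\mathbb R_{>0}\,Y_j(x)$, where $j$ is least with $Y_j(x)\ne0$.

**Lemma 1.** *The flows send $Y_1$ to positive multiples of itself, and $h\ell_x=\ell_{hx}$ for $h\in\Gamma$.*

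*Proof.* Let $\phi_t$ be the flow of $Y_i$, and put $u_j(t)=\phi_{-t}Y_j(\phi_tx)\in T_xM$. Then $u_j'=\sum_{l\le j}c^l_{ij}(\phi_tx)\,u_l$. If $u_1,\dots,u_{j-1}$ vanish at $t=0$, they vanish identically. In that case $u_j(t)=\exp(\int_0^tc_{ij}^j)\,u_j(0)$. ∎

### 2.3 Euclidean jets

For $k\ge1$, a *Euclidean $k$-jet* at $x$ is a pair $p=(g,\lambda)$. Here $g$ is an inner product on $T_xM$, and $\lambda$ is the $k$-jet of a map $(M,x)\to(T_xM,0)$ whose derivative at $x$ is the identity. Write $|\cdot|_p$ for the norm of $g$.

These pairs form a bundle $P^k\to M$ with **convex** fibres $P^k_x$. Write $P^k_A$ for its restriction to $A$. An invertible $k$-jet $h$ acts by the affine map
$$(g,\lambda)\mapsto(h_*g,\ Dh(x)\circ\lambda\circ h^{-1}).$$

Let $\exp$ be the Riemannian exponential map of $M$, restricted to short vectors. Each $p\in P^k_x$ has a preferred chart
$$E_p=\exp_x\circ\, Q_p ,$$
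defined near $0\in T_xM$. Here $Q_p$ is the polynomial of degree at most $k$ for which the $k$-jet of $E_p$ is $\lambda^{-1}$. Recording $x,g,g^{-1}$ and $Q_p$ as ambient tensors embeds $P^k$ as a closed submanifold of a Euclidean space. All the operations above are definable.

Conversely, let $E$ be a local diffeomorphism from a Euclidean vector space to $M$. At a point $v$ it defines a Euclidean $j$-jet $[E,v]_j$ based at $E(v)$: transport the inner product by $DE(v)$, and take the $j$-jet of $DE(v)\circ(E^{-1}-v)$. We have $h[E,v]_j=[hE,v]_j$ and $[E_p,0]_k=p$.

For $p$ in a compact set, the $E_p$ are embeddings on a ball of fixed radius, with uniform bounds on each derivative of $E_p$ and $E_p^{-1}$. If two charts $E,\tilde E$ with such bounds have the same $N$-jet at $0$, Taylor's formula gives
$$[E,v]_j-[\tilde E,v]_j=O(|v|^{N+1-j})\qquad(j\le N).\tag{1}$$

### 2.4 Admissible fields

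Let $A$ be compact, definable and invariant. An *admissible field along $A$*, of order $k$, is a continuous definable map $\xi$ on $\Omega\setminus P^k_A$, where $\Omega$ is a definable open neighbourhood of $P^k_A$ in $P^k$, with two properties:

- For $p\in P^k_y$, the value $\xi(p)$ is a $p$-unit vector in $T_yM$.
- Whenever $h_i\in\Gamma$ and $p_i\notin P^k_A$ converges to a point of $P^k_A$,
$$h_i^{-1}\xi(h_ip_i)-\xi(p_i)\to0 .\tag{2}$$

For a continuous section $\sigma$ of $P^k$, the vector field $\operatorname{dist}(\cdot,A)\,(\xi\circ\sigma)$, extended by zero on $A$, has $A$ as a block. Its index is independent of $\sigma$, because the fibres are convex. Call it $\operatorname{ind}\xi$. It is $0$ if $A=\emptyset$.

**Lemma 2.** *There is an integer $\Lambda\geq1$ with the following property. Suppose that $p_i\in P^k_{y_i}$, with $y_i\notin A$, converges to a point of $P^k_A$, and that $|p_i'-p_i|\le\operatorname{dist}(y_i,A)^\Lambda$. Then $\xi(p_i')-\xi(p_i)\to0$.*

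*Proof.* Take a closed definable neighbourhood $\Omega_0\subset\Omega$ of $P^k_A$. The map $\xi$ is uniformly continuous on the compact set
$$\{p\in\Omega_0:\ \operatorname{dist}(y,A)\ge s,\ |p|\le1/s\},$$
where $y$ is the base point of $p$. By (O2) there is $\kappa$ such that, for small $s$, points of this set at distance at most $s^\kappa$ have images at distance at most $s$. Take $\Lambda=\kappa+1$ and $s=\frac12\operatorname{dist}(y_i,A)$. ∎

**Theorem 3 (reduction).** *Suppose that $A\ne\emptyset$ contains no common zero of the system, and let $\xi$ be admissible along $A$. Then there are a compact definable invariant set $A'\subset A$ with $\dim A'<\dim A$ and an admissible field $\xi'$ along $A'$ such that $\operatorname{ind}\xi'=\operatorname{ind}\xi$.*

The proof occupies Sections 4–6. Iterating until the set is empty gives:

> **(∗)** If $A$ contains no common zero, every admissible field along $A$ has index $0$.

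## 3. Deduction of the main results

**Theorem A.** A block $K$ of $Y_1$ is compact and semianalytic, and it is invariant by Lemma 1. By the same lemma, $\xi(p)=Y_1/|Y_1|_p$ is exactly invariant, so it is admissible along $K$. Its index is the index of $K$. Apply (∗). ∎

**Corollary B.** A finite commuting family with $Y_1=X$ is triangular. Infinite families follow by compactness of $K$. If $Y$ tracks $X$, then $(X,Y)$ is triangular. ∎

**Theorem C, (1)⇒(2).** A basis of the Lie algebra adapted to a flag of ideals gives a triangular system with constant coefficients. Its common zeros are the fixed points of $G$. If $\partial M=\emptyset$, the whole zero set of $Y_1$ is a block of index $\chi(M)$, and Theorem A applies.

Otherwise, regard $M$ as a domain with analytic boundary in a manifold without boundary. The fields and their bracket relations extend to a neighbourhood of $M$. Take $A=M$, and let $\xi(p)$ be the $p$-unit gradient of the signed distance to $\partial M$, taken positive outside $M$. It extends continuously to $\partial M$ as the outward $p$-unit normal, which is exactly invariant. Thus $\xi$ is admissible. Its index is $\chi(M)$ by the Poincaré–Hopf theorem. Apply (∗).

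**(2)⇒(1).** Suppose first that $G$ is not solvable. Its Lie algebra then has a nonzero semisimple quotient $\mathfrak s$, and $G$ acts on the manifold of Borel subalgebras of $\mathfrak s\otimes\mathbb C$. This manifold is compact, and its Euler characteristic is the order of the Weyl group. There is no fixed point, since no Borel subalgebra is an ideal.

Suppose now that $G$ is solvable but not supersoluble. Let $\mathfrak q$ be a non-supersoluble quotient of its Lie algebra of least dimension, and let $\mathfrak a$ be a minimal nonzero ideal of $\mathfrak q$. Then $\mathfrak q/\mathfrak a$ is supersoluble, so $\dim\mathfrak a>1$. By Lie's theorem, $\mathfrak a\cong\mathbb C$ and $\mathfrak q$ acts on it through a non-real character $\mu$.

Choose $Z$ with $\mu(Z)\notin\mathbb R$. The generalized eigenspaces of $\operatorname{ad}Z$ with real eigenvalues span a subalgebra $\mathfrak b$ complementary to $\mathfrak a$. Thus $a+b\mapsto(z\mapsto\mu(b)z+a)$ is a homomorphism $\mathfrak q\to\mathfrak{aff}(\mathbb C)$.

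The corresponding image of the universal cover of $G$ contains all translations and an element with non-real linear part. It has trivial centre, so the homomorphism descends to $G$. The resulting action on $\mathbb{RP}^2\supset\mathbb C$ has no fixed point, and $\chi(\mathbb{RP}^2)=1$. This extends an example in [HW]. ∎

**Corollary D.** In an Iwasawa decomposition $G=KAN$, the group $AN$ is supersoluble, so it fixes a point $x$. Then $Gx=Kx$ is compact. ∎

## 4. Two lemmas on linear groups

Let $\operatorname{Pos}(V)$ denote the space of inner products on a finite-dimensional real vector space $V$.

**Lemma 4.** *Let $H\subset GL(V)$ be a definable subgroup. There is a continuous definable $H$-equivariant map $R:\operatorname{Pos}(V)\to\operatorname{Pos}(V)$ whose image is a single $H$-orbit. For a definable family of groups, the maps can be chosen to form a definable family.*

*Proof.* Choose a composition series $(V_i)$ of the $H$-module $V$. Put $\bar V=\bigoplus V_i/V_{i-1}$ and $\bar P=\prod\operatorname{Pos}(V_i/V_{i-1})$. An inner product $p$ on $V$ is the same as a pair $(\bar p,\sigma)$, where $\bar p\in\bar P$ and $\sigma:\bar V\to V$ is a splitting of the filtration.

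Let $\mathsf N$ be the unipotent group of filtration-preserving maps acting trivially on $\bar V$. It acts simply transitively on splittings. The group $\mathsf U=H\cap\mathsf N$ is unipotent with finitely many components, hence connected. The image $\bar H$ of $H$ in $GL(\bar V)$ is definable, hence closed.

*Choice of the orbit.* Let $L$ be a maximal compact subgroup of $H$. It meets every component of $H$, and its image is maximal compact in $\bar H$ [Ho, Ch. XV].

Since $\bar V$ is completely reducible, the Zariski closure $Z$ of $\bar H$ is reductive. By Mostow's theorem [M], $Z$ is closed under adjoints for some inner product $\bar o$. Restricting to the summands, we may take $\bar o\in\bar P$. The orbit $Z\bar o$ is totally geodesic in the nonpositively curved symmetric space $\bar P$. By Cartan's fixed point theorem we may move $\bar o$ within this orbit so that $L$ fixes it.

By Zariski density, the Lie algebra of $\bar H$ contains the derived algebra $\mathfrak s$ of $\operatorname{Lie}Z$. It therefore equals $\mathfrak s\oplus\mathfrak c$, with $\mathfrak c$ central in $\operatorname{Lie}Z$. The skew parts of elements of $\mathfrak c$ are central and fix $\bar o$. Replacing $\mathfrak c$ by its symmetric parts thus leaves the orbit of $\bar o$ unchanged, and gives a Lie algebra closed under adjoints. Hence $\bar O=H\bar o$ is a closed, connected, totally geodesic submanifold.

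The stabilizer of $\bar o$ in $\bar H$ is compact, so it equals the image of $L$. Choose an $L$-equivariant splitting $\sigma_0$, and put $o=(\bar o,\sigma_0)$ and $O=Ho$. Each fibre of $O\to\bar O$ is then a single $\mathsf U$-orbit.

*Projection to $\bar O$.* Given $p=(\bar p,\sigma)$, consider the function $\bar q\mapsto\operatorname{tr}(\bar p^{-1}\bar q+\bar q^{-1}\bar p)$. It is proper, locally uniformly in $\bar p$. Along a nonconstant geodesic it has the form $\sum_i(c_ie^{\lambda_it}+c_i'e^{-\lambda_it})$, with $c_i,c_i'>0$ and some $\lambda_i\ne0$, so it is strictly convex. It therefore has a unique minimizer $\bar q\in\bar O$, which depends continuously and equivariantly on $p$.

*Lifting to $O$.* Let $\mathfrak n^j=\{z: zV_i\subset V_{i-j}\text{ for all }i\}$ and $\mathfrak u=\operatorname{Lie}\mathsf U$. Let $\mathfrak w_p$ be the sum, over $j\ge1$, of the $p$-orthogonal complements of $(\mathfrak u\cap\mathfrak n^j)+\mathfrak n^{j+1}$ in $\mathfrak n^j$. Every element of $\mathsf N$ is uniquely $u\exp z$ with $u\in\mathsf U$ and $z\in\mathfrak w_p$, as one sees by solving successively modulo $\mathfrak n^2,\mathfrak n^3,\dots$. The solution is continuous in the element and in $p$.

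Consequently exactly one point of $O$ has the form $(\bar q,\exp(z)\sigma)$ with $z\in\mathfrak w_p$. Call it $R(p)$. The map $R$ is equivariant, and it is continuous because $O\to\bar O$ has local sections.

This recipe is first-order in $H$, $(V_i)$ and $o$. So is the assertion that it yields a continuous equivariant map onto $Ho$. Definable choice of $(V_i)$ and $o$ gives the statement for families. ∎

The next lemma removes the dependency set.

**Lemma 5.** *Let $T=\mathbb R^d\oplus\nu$, with $\nu=\mathbb R^{n-d}$. Let $L\subset O(d)\times O(n-d)$ be a compact group fixing a nonzero vector of $\mathbb R^d$. There is an integer $D=D(L)$ with the following property.*

*For every definable equivariant map $\varphi$ from a punctured ball of $\nu$ to $T\setminus0$, there is an equivariant polynomial $w:\nu\to T$ of degree at most $D$ such that $w(0)\ne0$ and $\varphi(v)\wedge w(v)\ne0$ for all small $v\neq0$.*

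*Proof.* Let $L_v$ be the stabilizer of $v$. A vector in the fixed space $T^{L_v}$ defines an equivariant map on the orbit $Lv$. Approximating this map by polynomials and averaging shows that the values at $v$ of equivariant polynomials are dense in $T^{L_v}$. They form a linear subspace, so they fill it.

By Hilbert's theorem, the equivariant polynomials form a finitely generated module over the invariant polynomials. So for some $D$, the space $\mathcal C$ of those of degree at most $D$ evaluates onto $T^{L_v}$ at every $v$.

There are finitely many conjugacy classes of stabilizers in $\nu$. For a representative $J$, put
$$Z_J=\{(v,w):\ L_v=J,\ w\in\mathcal C,\ w(v)\in\mathbb R\varphi(v)\}.$$
We have $v\in\nu^J$ and $0\neq\varphi(v)\in T^J$. The fibre over $v$ therefore has codimension $\dim T^J-1\ge\dim\nu^J$ in $\mathcal C$. Hence $\dim Z_J\le\dim\mathcal C$.

For $w$ outside a subset of smaller dimension, the fibres of all the $Z_J$ over $w$ are finite, and $w(0)\neq0$. The dependency set of $\varphi$ and $w$ is then a finite union of $L$-orbits, so it misses a small punctured ball. ∎

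## 5. Filling in the top stratum

Assume the hypotheses of Theorem 3. Let $\xi$ have order $k$, and put $d=\dim A$ and $N=k+\Lambda$.

Let $S_0$ be the set of points near which $A$ is a $d$-dimensional $C^2$ submanifold. It is definable, invariant and open in $A$, and $\dim(A\setminus S_0)<d$. By invariance,
$$\ell_x\subset T_xS_0\qquad(x\in S_0).\tag{3}$$

Put $\nu_x=T_xM/T_xS_0$ and
$$B=\{(p,v):\ x\in S_0,\ p\in P^N_x,\ v\in\nu_x\}.$$
Write $B_\Sigma$ for the part of $B$ over $\Sigma\subset S_0$. The *zero section* is $\{v=0\}$. When $(p,v)$ is inserted in a chart, or lengths and distances are measured, $v$ stands for its representative that is $p$-orthogonal to $T_xS_0$. If $d=n$, statements about $v\ne0$ are vacuous.

Near each point of the zero section, $\operatorname{dist}(E_p(v),A)\asymp|v|$. On a definable punctured open neighbourhood of the zero section we may therefore define
$$f(p,v)=DE_p(v)^{-1}\,\xi([E_p,v]_k)\in T_xM .$$
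This is a $p$-unit vector, continuous and definable in $(p,v)$. If $h_i\in\Gamma$ and $z_i=(p_i,v_i)$ tends to a point of the zero section, then
$$h_i^{-1}f(h_iz_i)-f(z_i)\to0.\tag{4}$$
Indeed, $h\circ E_p$ and $E_{hp}\circ Dh(x)$ have the same $N$-jet at $0$. By (1), $[E_{hp},hv]_k-h[E_p,v]_k=O(|v|^{\Lambda+1})$. Lemma 2 and (2) now give (4).

**Proposition 6.** *There exist an invariant definable open set $S\subset S_0$ with $\dim(A\setminus S)<d$, a definable open neighbourhood $\mathcal V$ of the zero section in $B_S$, and a continuous definable map $\Psi$ on $\mathcal V\times(0,\infty)$, such that:*

1. *$\Psi(p,v,\rho)$ is a $p$-unit vector in $T_xM$, equal to $f(p,v)$ when $|v|_p\ge\rho$.*
2. *If $z_i$ tends to a point of the zero section of $B_S$, and $h_i\in\Gamma$ and $\rho_i>0$ are arbitrary, then $h_i^{-1}\Psi(h_iz_i,\rho_i)-\Psi(z_i,\rho_i)\to0$.*

*Proof.* **Step 1: a groupoid of symmetries.** Consider invertible $N$-jets $\gamma:(M,x)\to(M,x')$, with $x,x'\in S_0$, that send $T_xS_0$ to $T_{x'}S_0$ and $\ell_x$ to $\ell_{x'}$. For $z\in B_x$ put
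$$e(\gamma,z)=\gamma^{-1}f(\gamma z)-f(z).$$
Then
$$e(\beta\gamma,z)=\gamma^{-1}e(\beta,\gamma z)+e(\gamma,z).\tag{5}$$
Let $\mathcal G$ consist of those $\gamma$ for which $e(\gamma,z)\to0$ whenever $z\in B_x$ tends to a point of the zero section. It is definable, and it is a groupoid by (5). By (4) and Lemma 1, it contains the $N$-jets of the elements of $\Gamma$ at points of $S_0$.

Let $H_x$ be the group of elements of $\mathcal G$ from $x$ to itself. We claim that
$$e(\gamma_i,z_i)\to0\quad\text{if }\gamma_i\to\gamma\text{ in }H_x\text{ and }z_i\to(p,0)\text{ in }B_x.\tag{6}$$
Extend $e$ by zero on the zero section. It is continuous for each fixed $\gamma\in H_x$. By (O3) it is jointly continuous over a nonempty open subset of $H_x$, so (6) holds for some limit $\gamma_0$. In general, write $\gamma_i=\beta\gamma_i'$ with $\beta=\gamma\gamma_0^{-1}$, and use (5).

**Step 2: reduction to a compact group.** Choose a definable set of representatives $b$ for the $\mathcal G$-orbits in $S_0$. The group $H_b$ is a definable subgroup of $GL(V)$, where $V$ is the space of $N$-jets of functions vanishing at $b$.

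There are continuous, definable, equivariant maps
$$P^N_b\to\operatorname{Pos}(V)\to P^N_b .$$
For the first, $\lambda$ identifies $V$ with a space of polynomials on $T_bM$, and we use the $L^2$ product of the standard Gaussian measure of $g$. For the second, an inner product on $V$ splits the differential $V\to T_b^*M$ orthogonally. Such a splitting is precisely a jet $\lambda$, and it gives an inner product on $T_b^*M$.

The first map shows that $H_b$ acts properly on $P_b^N$. Inserting the map of Lemma 4 between the two gives a continuous equivariant map $R_b:P^N_b\to P^N_b$ onto one orbit $H_bo_b$. We choose $R_b$ and $o_b$ definably in $b$.

The stabilizer $L_b$ of $o_b$ is compact. It preserves both the ray $\ell_b$ and a norm. By (3), **it fixes a nonzero vector of $T_bS_0$.**

**Step 3: equivariant models.** For small nonzero $v\in\nu_b$, let $\varphi_b(v)$ be the centre of the smallest closed $o_b$-ball containing
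$$\{\gamma^{-1}f(o_b,\gamma v):\gamma\in L_b\}.$$
The map $\varphi_b$ is continuous, definable and $L_b$-equivariant. By (6), $\varphi_b(v)-f(o_b,v)\to0$ as $v\to0$. Restrict it to a definably chosen punctured ball on which it is nonzero.

Identify $(T_bM,T_bS_0)$ isometrically and definably with $(\mathbb R^n,\mathbb R^d)$. A compact Lie group has only countably many conjugacy classes of closed subgroups [Pa, §1.7]. By (O1), the definable family of images of the $L_b$ in $O(d)\times O(n-d)$ meets only finitely many classes. Lemma 5 therefore gives polynomials $w_b$ for the maps $\varphi_b$ with degrees bounded independently of $b$. We choose them definably in $b$.

Now transport these objects. If $\gamma\in\mathcal G$ goes from $b$ to $x$, put $R=\gamma R_b\gamma^{-1}$ on $P_x^N$. Given $p\in P^N_x$, choose such a $\gamma$ with $\gamma o_b=Rp$, and put
$$\varphi(p,v)=\gamma\varphi_b(\gamma^{-1}v),\qquad w(p,v)=\gamma w_b(\gamma^{-1}v).$$
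Equivariance at $b$ makes all three definitions independent of $\gamma$. The maps $R,\varphi,w$ are definable and exactly $\mathcal G$-equivariant.

**Step 4: generic continuity.** Call $\Sigma\subset S_0$ *good* if:

- (a) $R$ and $w$ are continuous over $\Sigma$;
- (b) on a punctured neighbourhood of the zero section in $B_\Sigma$, the map $\varphi$ is defined and continuous, and $\varphi\wedge w\ne0$;
- (c) $f(Rp,v)-\varphi(p,v)\to0$ as $(p,v)$ tends, within $B_\Sigma$, to a point of its zero section.

Every single point is good. Indeed, properness gives $H_bo_b\cong H_b/L_b$. So for fixed $x$, the element $\gamma$ in Step 3 can be chosen locally continuously in $p$. This gives (a) and (b), and (c) follows from (5), (6) and Step 3.

For each $x$, take the largest open neighbourhood of the zero section in $B_x$ on which, for $v\neq0$, the conditions in (b) hold and $f(Rp,v)$ is defined. Apply (O3) to these neighbourhoods, to $R,w,\varphi$, and to the difference in (c) extended by zero. It follows that $S_0$ is a finite union of good definable sets.

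Let $S$ be the union of all good open subsets of $S_0$. It is good, because goodness is local. It is definable, because it suffices to test balls. It contains the interiors of the finitely many good sets just found, so $\dim(A\setminus S)<d$. By equivariance and (4), elements of $\Gamma$ send good sets to good sets. Hence $S$ is invariant.

**Step 5: the filling.** Over $S$, define a path $\Phi_\tau(p,v)$, for $0\le\tau\le3$, as follows.

- On $[0,1]$, put $\Phi_\tau(p,v)=f((1-\tau)p+\tau Rp,\ v)$, with the class $v\in\nu_x$ held fixed.
- On $[1,2]$, move linearly from $f(Rp,v)$ to $\varphi(p,v)$.
- On $[2,3]$, move linearly from $\varphi(p,v)$ to $w(p,v)$.

By (a)–(c), there is a definable open neighbourhood $\mathcal V$ of the zero section on which, for $v\ne0$, the whole path is defined, continuous and nonzero. Its endpoint $w$ is continuous and nonzero at $v=0$ as well.

Let $\Psi(p,v,\rho)$ be the $p$-normalization of $\Phi_\tau(p,v)$, where
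$$\tau=\max\bigl(0,\min(3,\ 4-4|v|_p/\rho)\bigr).$$
It is continuous and satisfies assertion 1.

For assertion 2, note that $\tau$ is exactly invariant. For $\tau\ge2$ the path is exactly equivariant. For $\tau\le2$ it is asymptotically equivariant by (4), because $h$ acts affinely on $p$ and commutes with $R$. In that range its length is bounded away from zero along the sequence, so normalization preserves the conclusion. ∎

## 6. Gluing: proof of Theorem 3

Put $A'=A\setminus S$. This set is compact, definable and invariant, and $\dim A'<d$. We insert $\Psi$ in a tube around $S$ that narrows towards $A'$.

### 6.1 Choice of exponents

For $s>0$, let $C_s$ be the compact set of $p\in P^N_x$ with $x\in A$, $\operatorname{dist}(x,A')\ge s$ and $|p|\le1/s$. There is an integer $\kappa_0\geq1$ for which the following two statements hold for all small $s$.

First, if $x,x'\in A$ and $\operatorname{dist}(x,A')\ge s$, then
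$$\operatorname{dist}(x'-x,\,T_xS)\le s^{-\kappa_0}|x'-x|^2 .\tag{7}$$
Second, if $p\in C_s$, $|v|_p\le s^{\kappa_0}$, $h\in\Gamma$ and $\rho>0$, then $(hp,hv)\in\mathcal V$ and
$$|h^{-1}\Psi(hp,hv,\rho)-\Psi(p,v,\rho)|\le s.\tag{8}$$
Indeed, for fixed $s$, some constant works in (7) by compactness and $C^2$ regularity, and some radius works in (8) by compactness and Proposition 6. Then (O2) supplies $\kappa_0$.

Put $\kappa=2\kappa_0+1$. The map $\Psi$ is uniformly continuous on the compact set
$$D_s=\{(p,v,\rho):\ p\in C_s,\ |v|_p\le s^{\kappa_0},\ s^\kappa\le\rho\le1\}.$$
By (O2) there is $\kappa_1$ such that, for small $s$,
$$\zeta,\zeta'\in D_s,\quad|\zeta-\zeta'|\le s^{\kappa_1}\quad\Longrightarrow\quad|\Psi(\zeta)-\Psi(\zeta')|\le s.\tag{9}$$
Only now do we choose the new order. Fix an integer $k'>\max(2N,4\kappa_1)$.

### 6.2 Tubular coordinates

For $q\in P^{k'}_y$, write $\xi(q)$ for the value of $\xi$ on the $k$-jet underlying $q$. Put
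$$\alpha(q)=\min\bigl(1,\inf\{|u|_q:E_q(u)\in A\}\bigr),$$
and define $\delta(q)$ in the same way with $A'$ in place of $A$. On any compact set of jets $q$, each of these functions is continuous where it is sufficiently small. There it is comparable to $\operatorname{dist}(y,A)$ or $\operatorname{dist}(y,A')$ respectively.

Define the tube
$$\mathcal T=\{q:\ y\notin A',\ \alpha(q)\le4\delta(q)^\kappa\}.$$
For $q$ near $P^{k'}_A$, let $a$ be a vector attaining $\alpha(q)$, and put
$$x=E_q(a),\qquad p=[E_q,a]_N,\qquad I=DE_q(a),\qquad v=-Ia .$$
The map $I$ is an isometry from $|\cdot|_q$ to $|\cdot|_p$, so $|v|_p=\alpha$.

**Lemma 7.** *Let a sequence $q\in\mathcal T$ converge to a point of $P^{k'}_A$. For any choice of minimizers $a$:*

1. *Eventually $x\in S$, the vector $v$ is $p$-orthogonal to $T_xS$, and $(p,v)\in\mathcal V$.*
2. *Eventually $|u-a|_q^2\le2(|u|_q^2-\alpha^2)$ whenever $E_q(u)\in A$ and $|u|_q\le2\alpha$. In particular, $a$ is unique.*
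3. *Along the terms with $\alpha>0$, we have $I^{-1}f(p,v)-\xi(q)\to0$.*

*Proof.* We have $\alpha\to0$, and the jets $p$ converge. If the limit lies over $S$, let $s$ be a small constant. If it lies over $A'$, let $s=\delta^2$, and note that $\operatorname{dist}(x,A')\asymp\delta$ because $\alpha=o(\delta)$. In both cases $p\in C_s$ eventually, and $\alpha s^{-\kappa_0}\to0$. Minimality makes $a$ orthogonal to $I^{-1}T_xS$. This proves assertion 1.

For assertion 2, we have $E_q(u)-x=I(u-a)+O(|u-a|^2)$. By (7), the distance from $u-a$ to $I^{-1}T_xS$ is $O(s^{-\kappa_0}|u-a|^2)$. Hence
$$|u|_q^2-|a|_q^2=|u-a|_q^2+2\langle a,u-a\rangle_q=\bigl(1+O(\alpha s^{-\kappa_0})\bigr)|u-a|_q^2 .$$

For assertion 3, the charts $u\mapsto E_p(Iu)$ and $u\mapsto E_q(a+u)$ have the same $N$-jet at $0$. Applying (1) at $u=-a$ gives
$$[E_p,v]_k-[E_q,0]_k=O(\alpha^{\Lambda+1}).$$
Since $\alpha\asymp\operatorname{dist}(y,A)$, Lemma 2 applies. Both $I$ and $DE_p(v)$ tend to the identity, and the assertion follows. ∎

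### 6.3 The new field

By Lemma 7 there is an open neighbourhood $\Omega_1$ of $P_A^{k'}$ with the following properties:

- On $\Omega_1$, the function $\alpha$ is continuous, and $\xi(q)$ is defined when $y\notin A$.
- On $\Omega_1\cap\mathcal T$, the minimizer $a$ is unique, and $a$, $I$ and $(p,v)\in\mathcal V$ depend continuously on $q$.
- On $\Omega_1\cap\mathcal T$, we have $|I^{-1}f(p,v)-\xi(q)|_q<1$ when $\alpha>0$.

The continuity of $a$ follows from its uniqueness and the continuity of $\alpha$. Taking the largest such open set makes $\Omega_1$ definable.

For $q\in\Omega_1\setminus P^{k'}_{A'}$ and $0<\rho\le\delta(q)^\kappa$, define $\Xi(q,\rho)$ as follows. If $\alpha\ge2\rho$, put $\Xi(q,\rho)=\xi(q)$. If $\alpha\le2\rho$, let it be the $q$-normalization of
$$(1-t)\,I^{-1}\Psi(p,v,\rho)+t\,\xi(q),\qquad t=\max(0,\alpha/\rho-1),$$
omitting the last term when $t=0$.

When $t>0$ we have $\Psi=f$, so the two unit vectors are less than $1$ apart and the combination is nonzero. The two definitions agree at $\alpha=2\rho$. Thus $\Xi$ is continuous and definable.

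On a definable neighbourhood of $P^{k'}_{A'}$ in $\Omega_1$ where $\delta$ is continuous, put
$$\xi'(q)=\Xi(q,\delta(q)^\kappa)\qquad(q\notin P^{k'}_{A'}).$$

### 6.4 The new field is admissible

Let a sequence $q\notin P^{k'}_{A'}$ converge to a point of $P^{k'}_{A'}$, and let $h$ be a sequence in $\Gamma$. We must show that $h^{-1}\xi'(hq)-\xi'(q)\to0$. We may pass to subsequences, and so assume that $h$ converges. Put $\rho=\delta^\kappa$, and mark the quantities belonging to $hq$ with a tilde.

The charts $E=E_q$ and $\tilde E=h^{-1}\circ E_{hq}\circ Dh(y)$ have the same $k'$-jet at $0$. Thus $\theta=E^{-1}\circ\tilde E$ satisfies $\theta(u)=u+O(|u|^{k'+1})$. Since $A$ and $A'$ are invariant,
$$\tilde\alpha=\alpha+O(\alpha^{k'+1}),\qquad\tilde\delta=\delta+O(\delta^{k'+1}),\qquad\tilde\rho=\rho\,(1+O(\delta^{k'})).$$

*Case 1: $\alpha\ge3\rho$ along the sequence.* Eventually $\xi'=\xi$ at both $q$ and $hq$, and (2) applies.

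*Case 2: $\alpha\le3\rho$ along the sequence.* Eventually $q$ and $hq$ both lie in $\mathcal T$. Applying Lemma 7(3) to the terms with $t>0$, we get
$$\xi'(q)=I^{-1}\Psi(p,v,\rho)+o(1),\qquad \xi'(hq)=\tilde I^{-1}\Psi(\tilde p,\tilde v,\tilde\rho)+o(1).\tag{10}$$

Let $a'=Dh(y)^{-1}\tilde a$. The vector $u=\theta(a')$ satisfies $E(u)\in A$ and $|u|_q=\alpha+O(\alpha^{k'+1})$. Lemma 7(2) gives $|u-a|^2=O(\alpha^{k'+2})$. Hence $a'-a=O(\delta^{k'/2})$.

By the definitions,
$$\tilde p=[h\tilde E,a']_N,\qquad \tilde v=-D(h\tilde E)(a')\,a',$$
$$hp=[hE,a]_N,\qquad hv=-D(hE)(a)\,a .$$
Using (1) and $k'>2N$, we obtain
$$(\tilde p,\tilde v,\tilde\rho)-(hp,hv,\rho)=O(\delta^{k'/2}).$$

Put $s=\delta^2$. Both triples eventually lie in $D_s$, as does $(p,v,\rho)$. Indeed, their jets are bounded, their base points are at distance $\asymp\delta$ from $A'$, their normal vectors are $O(\delta^{2\kappa_0+1})$, and $\rho,\tilde\rho\asymp\delta^\kappa$.

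Since $k'>4\kappa_1$, the two triples are eventually within $s^{\kappa_1}$ of each other. By (9) and then (8),
$$h^{-1}\Psi(\tilde p,\tilde v,\tilde\rho)-\Psi(p,v,\rho)\to0 .$$
The maps $I$ and $\tilde I$ tend to identity maps. So (10) gives $h^{-1}\xi'(hq)-\xi'(q)\to0$, as required.

### 6.5 The index is unchanged

Choose a continuous section $\sigma$ of $P^{k'}$ and a compact neighbourhood $W$ of $A$ with $\sigma(W)\subset\Omega_1$. For small $\epsilon>0$, the vector field
$$y\longmapsto\Xi\bigl(\sigma(y),\ \min(\epsilon,\delta(\sigma(y))^\kappa)\bigr)$$
is continuous and nowhere zero on $W\setminus A'$. It equals $\xi\circ\sigma$ near $\partial W$ and $\xi'\circ\sigma$ near $A'$. Therefore $\operatorname{ind}\xi'=\operatorname{ind}\xi$. This includes the case $A'=\emptyset$, where the field has no zero in $W$ and both indices vanish.

This completes the proof of Theorem 3, and hence of Theorems A and C and their corollaries. ∎
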